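\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Global large smooth solutions of the 3D incompressible Navier--Stokes--Fourier equations with temperature-dependent viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional incompressible Navier--Stokes--Fourier equations, with viscous heating and constant heat conductivity, on the torus and in the whole space. For the viscosity $\mu(\theta)=\mu_0\theta^\alpha$ with $\frac13\le\alpha\le\frac12$, we prove that smooth data of any size, with temperature bounded away from zero, generate a unique global smooth solution. The same holds for Sutherland's law when the initial temperature exceeds twice the Sutherland constant. No smallness, symmetry or high initial temperature is needed for the power laws. To our knowledge, this is the first global regularity theorem for this system with arbitrary data in three dimensions.
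\end{abstract}

\section{Introduction}
A viscous fluid is heated by its own friction, and its viscosity depends on its temperature. For an incompressible Newtonian fluid of unit density and unit heat capacity, this coupling is expressed by the Navier--Stokes--Fourier equations
\begin{equation}\label{nsf}
\left\{\begin{array}{l}
u_t+u\cdot\nabla u+\nabla P-\dv(2\mu(\theta)d)=f,\\
\theta_t+u\cdot\nabla\theta-\kappa\Delta\theta=2\mu(\theta)|d|^2,\\
\dv u=0,\\
u(x,0)=u_0(x),\quad \theta(x,0)=\theta_0(x).
\end{array}\right.
\end{equation}
Here $x\in\Omega$, where $\Omega=\mathbb T^3$ or $\mathbb R^3$. The unknowns are the velocity $u$, the temperature $\theta$ and the pressure $P$. The force $f$ and the constant $\kappa>0$ are given, and
\begin{equation}
d=d(u)=\tfrac12\bigl(\nabla u+(\nabla u)^\top\bigr).
\end{equation}
We assume that, for some $\theta_*\ge0$, the viscosity $\mu$ is smooth and positive on $(\theta_*,\infty)$ and satisfies
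\begin{equation}\label{vis}
0\le 2(\theta-\theta_*)\mu'(\theta)\le\mu(\theta),\qquad
\liminf_{\theta\to\infty}\theta^{-1/3}\mu(\theta)>0.
\end{equation}
The basic example, with $\theta_*=0$, is
\begin{equation}\label{power}
\mu(\theta)=\mu_0\theta^\alpha,\qquad \mu_0>0,\qquad \tfrac13\le\alpha\le\tfrac12.
\end{equation}
The exponent $\alpha=\frac12$ is the one that kinetic theory gives for hard spheres \cite{CC}.

For large data in three dimensions, the existing theory of \eqref{nsf} is a theory of weak solutions. These were constructed in various settings by Lions \cite{Li}, Naumann \cite{Na}, Feireisl--M\'alek \cite{FM} and Bul\'\i\v cek--Feireisl--M\'alek \cite{BFM}. Unbounded viscosities were treated by Bul\'\i\v cek--Lewandowski--M\'alek \cite{BLM}. Strong solutions are known to exist for short times or under smallness conditions; see \cite{Am,GL} and the references there. Regularity for large data is available for related models, such as the planar Boussinesq system without viscous heating \cite{WZ}.

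The works closest to ours omit the convective term in the momentum equation. Lederer--Lewandowski \cite{LL} estimated second derivatives of the velocity for a stationary system of this type with concave viscosity. Bul\'\i\v cek--Kaplick\'y--M\'alek \cite{BKM} proved $L^2$ maximal regularity for the periodic Stokes--Fourier system, for a restricted class of viscosities. When convection is kept, it has been known since Ladyzhenskaya \cite{La} that a viscosity growing fast enough with $|d|$ yields global strong solutions; see also \cite{MNRR}. That, however, replaces Newton's law by a nonlinear one. As far as we know, there was no viscosity law $\mu(\theta)$ for which smooth solutions of \eqref{nsf} were known to be global for all data.

Our starting point is an observation of Huang--Li--Zhang \cite{HLZ}; see also Yu \cite{Yu} for compressible flow. If the viscosity grows sufficiently fast with a scalar state variable, then a large value of that variable makes the Reynolds number small, whatever the speed of the fluid. In \cite{HLZ} the variable is the density. It is assumed to be large initially, it stays large by transport, and a global strong solution results.

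We apply this observation to the temperature, which the flow itself can make large. Under \eqref{power}, a structure of size $L$ and speed $V$ has Reynolds number
\[
Re=\frac{VL}{\mu_0\theta^\alpha}.
\]
Finite energy gives $V\lesssim L^{-3/2}$. If friction turns a fixed fraction of the kinetic energy into heat, then $\theta\gtrsim V^2$, and for $\alpha\le\frac12$ we find $Re\lesssim L^{3\alpha-1/2}$. So a concentrating flow should drive itself into the regime of small Reynolds number. This computation is only a guide, and the proof does not use it.

We now fix some notation. Integrals without a domain are over $\Omega$, and $H^\infty=\bigcap_{s\ge0}H^s(\Omega)$. We write
\[
\omega=\curl u,\qquad \dot g=g_t+u\cdot\nabla g.
\]
The constant $\bar\theta$ is the temperature at infinity if $\Omega=\mathbb R^3$, and the mean of $\theta_0$ if $\Omega=\mathbb T^3$. Our main result is the following.

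\begin{theorem}\label{main}
Let $\Omega=\mathbb T^3$ or $\mathbb R^3$, let $\kappa>0$, and let $\mu$ satisfy \eqref{vis}. Assume that $f\in C^\infty([0,\infty);H^\infty)$ and
\begin{equation}\label{data}
u_0,\ \theta_0-\bar\theta\in H^\infty,\qquad \dv u_0=0,\qquad
\underline\theta\triangleq\inf\theta_0>\theta_*.
\end{equation}
Then \eqref{nsf} has a unique global solution satisfying
\begin{equation}\label{class}
u,\ \theta-\bar\theta,\ \nabla P\in C^\infty([0,\infty);H^\infty),\qquad \theta\ge\underline\theta.
\end{equation}
If $f=0$, then the quantity $H(t)\triangleq\|\nabla u\|_{L^2}^2+\|\nabla\sqrt{\theta-\theta_*}\|_{L^2}^2$ obeys
\begin{equation}\label{unif}
\sup_{t\ge0}H(t)\le C\bigl(1+H(0)\bigr)\exp\bigl(C\|u_0\|_{L^2}^2\bigr),
\end{equation}
where $C$ depends only on $\Omega,\kappa,\mu,\theta_*$ and $\underline\theta$. If in addition $\Omega=\mathbb T^3$, then $H(t)$ decays exponentially as $t\to\infty$.
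\end{theorem}

\begin{remark}
Sutherland's law $\mu=\mu_0\theta^{3/2}/(\theta+S)$ satisfies \eqref{vis} with $\theta_*=2S$, because
\[
2(\theta-2S)\frac{\mu'}{\mu}=1-\frac{6S^2}{\theta(\theta+S)}.
\]
For air $S\approx110\,$K, so the condition on $\theta_0$ is that it stay above about $221\,$K.
\end{remark}

\begin{remark}
In contrast with \cite{HLZ}, nothing is assumed about the initial Reynolds number. For the law \eqref{power}, the constants $\mu_0,\kappa,\underline\theta$ may be as small, and $u_0$ as large, as one wishes.
\end{remark}

\begin{remark}
The theorem says nothing about constant viscosity, for which the temperature does not act on the velocity. Our proof also does not cover $\alpha>\frac12$, domains with walls, or a conductivity proportional to $\mu(\theta)$, which is what kinetic theory predicts for a gas.
\end{remark}

Let us comment on the proof. There are two obstacles: the coupling through $\mu(\theta)$, for which the energy gives too little control even without convection, and vortex stretching.

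The first is removed by the unknown $\sigma=\sqrt{\theta-\theta_*}$. When the equations for $(u,\sigma)$ are differentiated in space or in time, the terms coming from viscosity, heating and conduction add up to a sum of squares (Lemma \ref{squares}). This is where the first condition in \eqref{vis} is used. Second-order estimates for such systems go back to \cite{LL,BKM}, and the square root has served as a good unknown in turbulence models \cite{CFS}.

For the second obstacle, we add to the $H^1$ energy the integrals of $|\nabla\sigma|^2$ and $|\omega|^2$ against suitable functions of $\sigma$, in the spirit of Bernstein's method. Heating then produces the quartic dissipation terms $\sigma^{-4/3}|d|^2|\nabla\sigma|^2$ and $\sigma^{-2}|d|^2|\omega|^2$. These are the quantitative form of the drop in Reynolds number. The pressure does not appear, since the weights act only on $\nabla\sigma$ and $\omega$.

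Friction does not see rigid rotation, so the second term could be small where $\omega$ is large. A kinematic inequality (Lemma \ref{kin}) overcomes this, and the $H^1$ estimate closes by Gronwall's inequality, as it does in two dimensions. An estimate of the time derivatives, as in \cite{Ho,HLZ}, then gives an $H^2$ bound, which suffices for continuation.

\section{Preliminaries}
We begin with local existence and a continuation criterion.

\begin{lemma}\label{local}
Under the assumptions of Theorem \ref{main}, there is a maximal time $T^*\in(0,\infty]$ and a unique solution of \eqref{nsf} with the properties \eqref{class} on $[0,T^*)$. If $T^*<\infty$, then
\begin{equation}\label{crit}
\sup_{0\le t<T^*}\bigl(\|u\|_{H^2}+\|\theta-\bar\theta\|_{H^2}\bigr)=\infty.
\end{equation}
\end{lemma}

\begin{proof}
This is the usual energy method (see \cite{Ta}), and we give the estimate on which it rests. Modify $\mu$ on $(-\infty,\underline\theta)$ so that it is smooth on $\mathbb R$ with a positive lower bound. Put $U=(u,\theta-\bar\theta)$, and let $s\ge2$ be an integer. We write $K$ for constants that depend on $s$, on the coefficients, and on an upper bound for $\|U\|_{H^2}$. Such a bound controls $\|U\|_{L^\infty}$ and $\|\nabla U\|_{L^6}$.

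Moser's product inequalities, in particular
\[
\|\partial^ag\,\partial^bh\|_{L^2}\le C\bigl(\|g\|_{L^6}\|h\|_{W^{k,3}}+\|g\|_{W^{k,3}}\|h\|_{L^6}\bigr),\qquad |a|+|b|\le k,
\]
and his composition inequality for $\mu(\theta)$ give
\begin{align*}
&\sum_{|a|\le s}\|\partial^a(\mu d)-\mu\partial^ad\|_{L^2}+\bigl\|\mu|d|^2\bigr\|_{H^{s-1}}+\|u\otimes U\|_{H^s}\\
&\qquad\le K\bigl(\|U\|_{W^{s,3}}+\|U\|_{H^s}\bigr)\le K\|U\|_{H^s}^{1/2}\|U\|_{H^{s+1}}^{1/2}.
\end{align*}
Apply $\partial^a$ to the equations, test with $\partial^aU$, and sum over $|a|\le s$. After one integration by parts,
\[
\frac{d}{dt}\|U\|_{H^s}^2+c\|\nabla U\|_{H^s}^2\le K\|U\|_{H^s}^{1/2}\|U\|_{H^{s+1}}^{3/2}+2\|f\|_{H^s}\|U\|_{H^s}.
\]
Young's inequality yields
\begin{equation}\label{Hs}
\frac{d}{dt}\|U\|_{H^s}^2\le K\|U\|_{H^s}^2+\|f\|_{H^s}^2.
\end{equation}
The same bound holds for the Friedrichs approximations. With $s=2$ it gives a lifespan that is uniform in the approximation. For larger $s$ it propagates $H^s$ regularity as long as $\|U\|_{H^2}$ is bounded. Compactness gives existence and \eqref{crit}, and an $L^2$ estimate for the difference of two solutions gives uniqueness.

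Finally, testing the temperature equation with $(\underline\theta-\theta)_+$ shows that $\theta\ge\underline\theta$. So the modification of $\mu$ plays no role.
\end{proof}

We shall use the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|g\|_{L^p}\le C\|g\|_{L^2}^{\frac{6-p}{2p}}\|\nabla g\|_{L^2}^{\frac{3p-6}{2p}},\qquad 2\le p\le6.
\end{equation}
It holds on $\mathbb R^3$, and on $\mathbb T^3$ for $g$ of mean zero. For divergence-free $v$ we have
\begin{equation}\label{korn}
\|\nabla v\|_{L^2}^2=2\|d(v)\|_{L^2}^2=\|\curl v\|_{L^2}^2.
\end{equation}
We also need the pointwise identities
\begin{equation}\label{point}
\partial_j\partial_ku_i=\partial_jd_{ik}+\partial_kd_{ij}-\partial_id_{jk},\qquad
\partial_k\omega_i=2\epsilon_{ijl}\partial_jd_{lk},
\end{equation}
where $\epsilon_{ijl}$ is the alternating symbol and repeated indices are summed.

The next inequality is known; see for instance \cite{JM}. We include its short proof.

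\begin{lemma}\label{loghess}
If $\inf\sigma>0$ and $\sigma$ differs from a constant by a function in $H^\infty$, then
\[
\int\bigl(|\nabla^2\sigma|^2+\sigma^{-2}|\nabla\sigma|^4\bigr)dx\le C\int\sigma^2|\nabla^2\log\sigma|^2dx.
\]
\end{lemma}

\begin{proof}
With $\ell=\log\sigma$, integration by parts gives
\begin{align*}
\int\sigma^2|\nabla\ell|^4dx&=\frac12\int|\nabla\ell|^2\nabla\ell\cdot\nabla(\sigma^2)\,dx\\
&=-\frac12\int\sigma^2\bigl(|\nabla\ell|^2\Delta\ell+2\nabla\ell\cdot\nabla^2\ell\,\nabla\ell\bigr)dx
\le2\int\sigma^2|\nabla\ell|^2|\nabla^2\ell|\,dx.
\end{align*}
Hence $\int\sigma^2|\nabla\ell|^4dx\le4\int\sigma^2|\nabla^2\ell|^2dx$. It remains to note that $\nabla^2\sigma=\sigma(\nabla^2\ell+\nabla\ell\otimes\nabla\ell)$.
\end{proof}

The last lemma of this section says that large vorticity must overlap with strain.

\begin{lemma}\label{kin}
For every vector field $u\in H^\infty$,
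\begin{equation}\label{kin1}
\|\omega\|_{L^5}^{5/2}\le C\Bigl(\bigl\||\omega|^{3/2}|d|\bigr\|_{L^2}+\bigl\||\omega|^{1/2}|d||\nabla\omega|\bigr\|_{L^{6/5}}+\|\omega\|_{L^2}^{5/2}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $g=|\omega|^{5/2}$. By the second identity in \eqref{point},
\[
\partial_kg=5\epsilon_{ijl}|\omega|^{1/2}\omega_i\,\partial_jd_{lk}=\partial_jM_{kj}+R_k,
\]
where
\[
M_{kj}=5\epsilon_{ijl}|\omega|^{1/2}\omega_id_{lk},\qquad
R_k=-5\epsilon_{ijl}d_{lk}\,\partial_j\bigl(|\omega|^{1/2}\omega_i\bigr).
\]
Thus $|M|\le C|\omega|^{3/2}|d|$ and $|R|\le C|\omega|^{1/2}|d||\nabla\omega|$. On the Fourier side,
\[
|\hat g(\xi)|\le C\bigl(|\hat M(\xi)|+|\xi|^{-1}|\hat R(\xi)|\bigr),\qquad \xi\ne0.
\]
Plancherel's theorem and the dual of the embedding $H^1\subset L^6$, in its homogeneous form, give
\[
\|g-\bar g\|_{L^2}\le C\bigl(\|M\|_{L^2}+\|R\|_{L^{6/5}}\bigr).
\]
Here $\bar g=0$ on $\mathbb R^3$, and $\bar g$ is the mean of $g$ on $\mathbb T^3$. In the latter case
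\[
\bar g\le C\|\omega\|_{L^2}^{5/3}\|\omega\|_{L^5}^{5/6}\le\delta\|\omega\|_{L^5}^{5/2}+C_\delta\|\omega\|_{L^2}^{5/2}
\]
for any $\delta>0$. Since $\|g\|_{L^2}=\|\omega\|_{L^5}^{5/2}$, this proves \eqref{kin1}.
\end{proof}

\section{A priori estimates}
Throughout this section $(u,\theta)$ is the solution of Lemma \ref{local} and $0<T<T^*$. The positive constants $c,C$ depend only on $\Omega,\kappa,\mu,\theta_*,\underline\theta$. Set
\[
\sigma=\sqrt{\theta-\theta_*},\qquad \nu(\sigma)=\mu(\theta_*+\sigma^2),\qquad \beta(\sigma)=\frac{\sigma\nu'(\sigma)}{\nu(\sigma)}.
\]
The first condition in \eqref{vis} says that $0\le\beta\le1$. In particular $\nu/\sigma$ is nonincreasing, with
\begin{equation}\label{hprime}
\Bigl(\frac\nu\sigma\Bigr)'=-(1-\beta)\frac{\nu}{\sigma^2}.
\end{equation}
Together with $\theta\ge\underline\theta$ and the second condition in \eqref{vis}, this gives
\begin{equation}\label{nu}
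\sigma\ge c,\qquad c\,\sigma^{2/3}\le\nu\le C\sigma.
\end{equation}
Dividing the temperature equation by $2\sigma$, we obtain
\begin{equation}\label{sig}
\dot\sigma=\kappa Q+\frac\nu\sigma|d|^2,\qquad Q\triangleq\Delta\sigma+\frac{|\nabla\sigma|^2}{\sigma}.
\end{equation}

Recall that $H=\|\nabla u\|_{L^2}^2+\|\nabla\sigma\|_{L^2}^2$. Define
\begin{gather*}
D_0\triangleq\int\nu|d|^2dx,\qquad
D_1\triangleq\int\bigl(\nu|\nabla^2u|^2+|\nabla^2\sigma|^2+\sigma^{-2}|\nabla\sigma|^4\bigr)dx,\\
\mathcal E_1(T)\triangleq\sup_{[0,T]}H+\int_0^TD_1\,dt,\qquad
\mathcal E_2(T)\triangleq\sup_{[0,T]}\bigl(\|u\|_{H^2}+\|\theta-\bar\theta\|_{H^2}\bigr),
\end{gather*}
and $E_0\triangleq\|u_0\|_{L^2}+\int_0^T\|f\|_{L^2}dt$. The purpose of this section is to prove the following proposition.

\begin{proposition}\label{key}
We have
\begin{equation}\label{E1}
\mathcal E_1(T)\le C\bigl(1+H(0)\bigr)\exp\Bigl(CE_0^2+C\int_0^T\|\nabla f\|_{L^2}dt\Bigr).
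\end{equation}
Moreover, for each $T_0<\infty$ there is a constant $K$, depending only on $T_0$, the coefficients and the data, such that
\begin{equation}\label{E2}
\mathcal E_2(T)\le K\qquad\text{whenever }T\le T_0.
\end{equation}
\end{proposition}

We start from the kinetic energy balance.

\begin{lemma}\label{energy}
We have $\sup_{[0,T]}\|u\|_{L^2}\le E_0$ and $\int_0^TD_0\,dt\le E_0^2$.
\end{lemma}

\begin{proof}
Both bounds follow from
\begin{equation}\label{bal}
\frac12\frac d{dt}\|u\|_{L^2}^2+2D_0=\int f\cdot u\,dx.\qedhere
\end{equation}
\end{proof}

The next lemma is the reason for introducing $\sigma$.

\begin{lemma}\label{squares}
Let $\partial$ be one of $\partial_t,\partial_1,\partial_2,\partial_3$, and put $v=\partial u$,  $\tau=\partial\sigma$. Then
\begin{equation}\label{master}
\begin{split}
\frac12\frac d{dt}\int\bigl(|v|^2+\tau^2\bigr)dx&+\int\nu|d(v)|^2dx+\kappa\int\sigma^2\Bigl|\nabla\frac\tau\sigma\Bigr|^2dx\\
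&\le-\int\bigl(v\cdot d\,v+\tau\,v\cdot\nabla\sigma\bigr)dx+\int\partial f\cdot v\,dx.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Apply $\partial$ to the momentum equation and test with the divergence-free field $v$. This gives
\begin{equation}\label{m1}
\frac12\frac d{dt}\int|v|^2dx+\int\nu\Bigl(2|d(v)|^2+2\beta\frac\tau\sigma\,d:d(v)\Bigr)dx=\int(\partial f\cdot v-v\cdot d\,v)\,dx.
\end{equation}
Applying $\partial$ to \eqref{sig} and using \eqref{hprime}, we get
\[
\dot\tau+v\cdot\nabla\sigma=\kappa\Bigl(\Delta\tau+\frac{2\nabla\sigma\cdot\nabla\tau}{\sigma}-\frac{|\nabla\sigma|^2\tau}{\sigma^2}\Bigr)+\frac{2\nu}\sigma\,d:d(v)-(1-\beta)\frac{\nu\tau}{\sigma^2}|d|^2.
\]
Test this with $\tau$. The terms containing $\kappa$ form the square $|\nabla\tau-\tau\nabla\sigma/\sigma|^2=\sigma^2|\nabla(\tau/\sigma)|^2$, so
\begin{equation}\label{m2}
\begin{split}
&\frac12\frac d{dt}\int\tau^2dx+\kappa\int\sigma^2\Bigl|\nabla\frac\tau\sigma\Bigr|^2dx\\
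&\qquad+\int\nu\Bigl((1-\beta)\frac{\tau^2}{\sigma^2}|d|^2-2\frac\tau\sigma\,d:d(v)\Bigr)dx=-\int\tau\,v\cdot\nabla\sigma\,dx.
\end{split}
\end{equation}
In the sum of \eqref{m1} and \eqref{m2}, the factor of $\nu$ is
\[
(1+\beta)|d(v)|^2+(1-\beta)\Bigl|d(v)-\frac\tau\sigma d\Bigr|^2.
\]
This is at least $|d(v)|^2$, because $0\le\beta\le1$.
\end{proof}

For spatial derivatives, the convective terms are controlled by
\[
N\triangleq\int|d|\bigl(|\omega|^2+|\nabla\sigma|^2\bigr)dx.
\]

\begin{lemma}\label{H1}
There is a constant $c_1>0$ such that
\begin{equation}\label{a0}
\frac{dH}{dt}+c_1D_1\le2N+2\|\nabla f\|_{L^2}\|\nabla u\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Sum \eqref{master} over $\partial=\partial_1,\partial_2,\partial_3$. The dissipation becomes
\[
\int\nu|\nabla d|^2dx+\kappa\int\sigma^2|\nabla^2\log\sigma|^2dx,
\]
which is at least $cD_1$ by \eqref{point} and Lemma \ref{loghess}. Next, $\partial_k\sigma\,\partial_ku\cdot\nabla\sigma=\nabla\sigma\cdot d\,\nabla\sigma$. Finally, since $\Delta u=-\curl\omega$ and $\curl(u\cdot\nabla u)=u\cdot\nabla\omega-d\,\omega$,
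\[
-\int\partial_ku\cdot d\,\partial_ku\,dx=\int(u\cdot\nabla u)\cdot\Delta u\,dx=\int\omega\cdot d\,\omega\,dx.\qedhere
\]
\end{proof}

To control $N$, we extract from the heating the two quantities
\[
G_1\triangleq\int\sigma^{-4/3}|d|^2|\nabla\sigma|^2dx,\qquad G_2\triangleq\int\sigma^{-2}|d|^2|\omega|^2dx.
\]
For this purpose we introduce the weights
\[
F_1(\sigma)=\frac{\sigma^{2/3}}{\nu(\sigma)},\qquad F_2(\sigma)=\int_\sigma^\infty\frac{ds}{s\,\nu(s)}.
\]
By \eqref{nu}, they satisfy
\begin{equation}\label{F}
\begin{gathered}
0<F_1\le C,\qquad F_1'=\Bigl(\frac23-\beta\Bigr)\frac{F_1}\sigma,\\
0<F_2\le C\sigma^{-2/3},\qquad F_2'=-\frac1{\sigma\nu},\qquad F_2''=\frac{1+\beta}{\sigma^2\nu}.
\end{gathered}
\end{equation}

\begin{lemma}\label{fisher}
The quantity $A_1\triangleq\int F_1|\nabla\sigma|^2dx$ satisfies
\begin{equation}\label{a1}
\frac{dA_1}{dt}+\frac16G_1\le C_1(D_1+N).
\end{equation}
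\end{lemma}

\begin{proof}
Since $\dv u=0$, we may differentiate under the integral along the flow. Thus
\[
\frac{dA_1}{dt}=\int\bigl(F_1'|\nabla\sigma|^2\dot\sigma+2F_1\nabla\sigma\cdot\nabla\dot\sigma\bigr)dx-2\int F_1\nabla\sigma\cdot d\,\nabla\sigma\,dx.
\]
The last term is at most $CN$. In the first integral we insert \eqref{sig}. By \eqref{F}, the contribution of $\kappa Q$ is
\[
\kappa\int Q\bigl(F_1'|\nabla\sigma|^2-2\dv(F_1\nabla\sigma)\bigr)dx
\le C\int\Bigl(|\nabla^2\sigma|+\frac{|\nabla\sigma|^2}\sigma\Bigr)^2dx\le CD_1.
\]
By \eqref{hprime} and \eqref{F}, the contribution of $\nu|d|^2/\sigma$ is
\[
\int\Bigl(\frac23-\beta-2(1-\beta)\Bigr)\sigma^{-4/3}|d|^2|\nabla\sigma|^2dx+2\int\sigma^{-1/3}\nabla\sigma\cdot\nabla|d|^2\,dx.
\]
The bracket equals $\beta-\frac43\le-\frac13$. The second term is at most
\[
\frac16G_1+24\int\sigma^{2/3}|\nabla d|^2dx\le\frac16G_1+CD_1.
\]
Adding these bounds gives \eqref{a1}.
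\end{proof}

\begin{lemma}\label{enstrophy}
The quantity $A_2\triangleq\int F_2|\omega|^2dx$ satisfies
\begin{equation}\label{a2}
\frac{dA_2}{dt}+\frac12G_2\le C_2\bigl(D_1+G_1+N+\|\nabla f\|_{L^2}\|\nabla u\|_{L^2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The vorticity equation is $\dot\omega=d\,\omega+\curl f+\curl\dv(2\nu d)$. Combining it with \eqref{sig}, we find
\begin{align*}
\frac{dA_2}{dt}&=\int F_2'\frac\nu\sigma|d|^2|\omega|^2dx+\kappa\int F_2'Q|\omega|^2dx\\
&\quad+2\int F_2\,\omega\cdot(d\,\omega+\curl f)\,dx+2\int\curl(F_2\omega)\cdot\dv(2\nu d)\,dx
\triangleq\sum_{i=1}^4I_i.
\end{align*}
By \eqref{F}, we have $I_1=-G_2$ and $I_3\le CN+C\|\nabla f\|_{L^2}\|\nabla u\|_{L^2}$.

Set $G_3=\int\sigma^{-2}\nu^{-1}|\nabla\sigma|^2|\omega|^2dx$. Integrating the term $\Delta\sigma$ by parts and using $\nu\ge c$, we get
\begin{align*}
I_2&=\kappa\int\Bigl(\frac{F_2'}\sigma-F_2''\Bigr)|\nabla\sigma|^2|\omega|^2dx-\kappa\int F_2'\nabla\sigma\cdot\nabla|\omega|^2dx\\
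&\le-2\kappa G_3+2\kappa\int\frac{|\nabla\sigma||\omega||\nabla\omega|}{\sigma\nu}dx\le-\kappa G_3+CD_1.
\end{align*}

Since $0\le\nu'\le\nu/\sigma$,
\[
I_4\le C\int\Bigl(F_2|\nabla\omega|+\frac{|\nabla\sigma||\omega|}{\sigma\nu}\Bigr)\Bigl(\nu|\nabla^2u|+\frac\nu\sigma|\nabla\sigma||d|\Bigr)dx.
\]
By \eqref{nu} and \eqref{F}, we have $F_2\nu^{1/2}\sigma^{-1}\le C\sigma^{-2/3}$. The four products are therefore bounded as follows:
\begin{align*}
\int F_2\nu|\nabla\omega||\nabla^2u|\,dx&\le CD_1,\\
\int F_2\frac\nu\sigma|\nabla\omega||\nabla\sigma||d|\,dx&\le CD_1^{1/2}G_1^{1/2},\\
\int\sigma^{-1}|\nabla\sigma||\omega||\nabla^2u|\,dx&\le D_1^{1/2}G_3^{1/2},\\
\int\sigma^{-2}|\nabla\sigma|^2|\omega||d|\,dx&\le D_1^{1/2}G_2^{1/2}.
\end{align*}
Hence $I_4\le\frac12G_2+\kappa G_3+C(D_1+G_1)$, and \eqref{a2} follows.
\end{proof}

We can now bound the convective terms by the total dissipation
\[
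G\triangleq D_1+G_1+G_2.
\]

\begin{lemma}\label{cubic}
For every $\delta\in(0,1)$,
\begin{equation}\label{N}
N\le\delta G+C_\delta D_0(1+H).
\end{equation}
\end{lemma}

\begin{proof}
We use repeatedly that, by \eqref{nu} and \eqref{korn},
\begin{equation}\label{low}
\|\omega\|_{L^2}^2+\|\sigma^{1/3}d\|_{L^2}^2\le CD_0,\qquad \|\sigma^{1/3}\nabla\omega\|_{L^2}^2\le CD_1.
\end{equation}

\emph{The term with $\nabla\sigma$.} We have the factorization
\[
|d||\nabla\sigma|^2=\bigl(\sigma^{-4/3}|d|^2|\nabla\sigma|^2\bigr)^{1/6}\bigl(\sigma^{2/3}|d|^2\bigr)^{1/3}|\nabla\sigma|^{5/3}.
\]
H\"older's inequality with exponents $6,3,2$, followed by \eqref{GN} and Young's inequality, gives
\begin{equation}\label{N1}
\begin{split}
\int|d||\nabla\sigma|^2dx&\le CG_1^{1/6}D_0^{1/3}\|\nabla\sigma\|_{L^{10/3}}^{5/3}\\
&\le CG^{2/3}\bigl(D_0\|\nabla\sigma\|_{L^2}^2\bigr)^{1/3}\le\delta G+C_\delta D_0H.
\end{split}
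\end{equation}

\emph{The term with $\omega$.} Since
\[
|\nabla(\sigma^{1/3}d)|^2\le C\sigma^{2/3}|\nabla d|^2+C\sigma^{-4/3}|d|^2|\nabla\sigma|^2,
\]
Sobolev's inequality gives
\begin{equation}\label{L6}
\|\sigma^{1/3}d\|_{L^6}^2\le C(G+D_0).
\end{equation}
The integrands in Lemma \ref{kin} factor as
\begin{align*}
|\omega|^{3/2}|d|&=|\omega|^{5/4}\bigl(\sigma^{-1}|d||\omega|\bigr)^{1/4}\bigl(\sigma^{1/3}|d|\bigr)^{3/4},\\
|\omega|^{1/2}|d||\nabla\omega|&=\bigl(\sigma^{-1}|d||\omega|\bigr)^{1/2}\bigl(\sigma^{1/3}|d|\bigr)^{1/2}\bigl(\sigma^{1/3}|\nabla\omega|\bigr).
\end{align*}
Apply H\"older's inequality with $\frac12=\frac14+\frac18+\frac18$ to the first, and with $\frac56=\frac14+\frac1{12}+\frac12$ to the second. By \eqref{low} and \eqref{L6},
\begin{align*}
\bigl\||\omega|^{3/2}|d|\bigr\|_{L^2}&\le\|\omega\|_{L^5}^{5/4}G_2^{1/8}\|\sigma^{1/3}d\|_{L^6}^{3/4}\le C\|\omega\|_{L^5}^{5/4}(G+D_0)^{1/2},\\
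\bigl\||\omega|^{1/2}|d||\nabla\omega|\bigr\|_{L^{6/5}}&\le CG_2^{1/4}\|\sigma^{1/3}d\|_{L^6}^{1/2}D_1^{1/2}\le C(G+D_0).
\end{align*}
Also $\|\omega\|_{L^2}^{5/2}\le CD_0(1+H)$. Lemma \ref{kin} and Young's inequality thus give
\begin{equation}\label{L5}
\|\omega\|_{L^5}^{5/2}\le CG+CD_0(1+H).
\end{equation}
Finally, by \eqref{korn} and $\|\omega\|_{L^4}\le\|\omega\|_{L^2}^{1/6}\|\omega\|_{L^5}^{5/6}$,
\[
\int|d||\omega|^2dx\le\|\omega\|_{L^2}^{4/3}\|\omega\|_{L^5}^{5/3}\le\delta\|\omega\|_{L^5}^{5/2}+C_\delta\|\omega\|_{L^2}^4.
\]
Since $\|\omega\|_{L^2}^4\le CD_0H$, this together with \eqref{L5} and \eqref{N1} proves \eqref{N}, after renaming $\delta$.
\end{proof}

\begin{lemma}\label{LE1}
The estimate \eqref{E1} holds.
\end{lemma}

\begin{proof}
With the constants of \eqref{a0}, \eqref{a1} and \eqref{a2}, choose
\[
\varepsilon_1=\frac{c_1}{4C_1},\qquad\varepsilon_2=\frac1{C_2}\min\Bigl\{\frac{c_1}4,\frac{\varepsilon_1}{12}\Bigr\},\qquad
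\mathcal H\triangleq H+\varepsilon_1A_1+\varepsilon_2A_2.
\]
The weights are positive and bounded, so $H\le\mathcal H\le CH$. Adding the three inequalities with these coefficients, we obtain
\[
\frac{d\mathcal H}{dt}+\frac{c_1}2D_1+\frac{\varepsilon_1}{12}G_1+\frac{\varepsilon_2}2G_2\le CN+C\|\nabla f\|_{L^2}\|\nabla u\|_{L^2}.
\]
By Lemma \ref{cubic} with $\delta$ small,
\begin{equation}\label{gron}
\frac{d\mathcal H}{dt}+cG\le C\bigl(D_0+\|\nabla f\|_{L^2}\bigr)(1+\mathcal H).
\end{equation}
Gronwall's inequality and Lemma \ref{energy} now give \eqref{E1}.
\end{proof}

In three dimensions an $H^1$ bound does not make the viscosity bounded. We therefore use Lemma \ref{squares} once more, this time for the time derivative.

\begin{lemma}\label{LE2}
The estimate \eqref{E2} holds.
\end{lemma}

\begin{proof}
In this proof $K$ denotes constants with the dependence stated in Proposition \ref{key}. Let
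\[
Y=\|u_t\|_{L^2}^2+\|\sigma_t\|_{L^2}^2.
\]
By the equations, $Y(0)\le K$. Take $\partial=\partial_t$ in \eqref{master}. Using $\nu\ge c$ and \eqref{korn}, we get
\[
\frac12\frac{dY}{dt}+c\|\nabla u_t\|_{L^2}^2\le\bigl(\|d\|_{L^3}+\|\nabla\sigma\|_{L^3}\bigr)Y^{1/2}\|u_t\|_{L^6}+\|f_t\|_{L^2}Y^{1/2}.
\]
We have $\|u_t\|_{L^6}\le C(\|\nabla u_t\|_{L^2}+Y^{1/2})$, and \eqref{GN} gives $\|d\|_{L^3}^2+\|\nabla\sigma\|_{L^3}^2\le C(H+D_1)$. Hence
\[
\frac{dY}{dt}\le C(1+H+D_1)Y+\|f_t\|_{L^2}^2.
\]
By Lemma \ref{LE1} and Gronwall's inequality,
\begin{equation}\label{Y}
\sup_{[0,T]}Y\le K.
\end{equation}

We now read \eqref{a0} at a fixed time. Its first term satisfies
\[
-\frac{dH}{dt}=2\int(\Delta u\cdot u_t+\Delta\sigma\,\sigma_t)\,dx\le CY^{1/2}D_1^{1/2}.
\]
Moreover, by \eqref{GN},
\[
N\le\|d\|_{L^2}\bigl(\|\omega\|_{L^4}^2+\|\nabla\sigma\|_{L^4}^2\bigr)\le CH^{3/4}D_1^{3/4}.
\]
Consequently,
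\[
D_1\le C\bigl(Y+H^3+\|\nabla f\|_{L^2}H^{1/2}\bigr)\le K\qquad\text{on }[0,T].
\]

It remains to bound the $L^2$ norms. For $u$ this is Lemma \ref{energy}. With $\bar\sigma=\sqrt{\bar\theta-\theta_*}$, integrating $\sigma_t$ in time and using \eqref{Y} gives $\|\sigma-\bar\sigma\|_{L^2}\le K$. So $u$ and $\sigma-\bar\sigma$ are bounded in $H^2$. Since $H^2$ is an algebra, the same is true of
\[
\theta-\bar\theta=(\sigma-\bar\sigma)^2+2\bar\sigma(\sigma-\bar\sigma).\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Proposition \ref{key}.} Combine Lemmas \ref{LE1} and \ref{LE2}.\qed

\section{Proof of Theorem \ref{main}}
Let $(u,\theta)$ be the maximal solution given by Lemma \ref{local}, and suppose that $T^*<\infty$. Proposition \ref{key} with $T_0=T^*$ gives $\mathcal E_2(T)\le K$ for all $T<T^*$, with $K$ independent of $T$. This contradicts \eqref{crit}. Therefore $T^*=\infty$, and the solution satisfies \eqref{class}. Uniqueness is part of Lemma \ref{local}.

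If $f=0$, then $E_0=\|u_0\|_{L^2}$ for every $T$, and \eqref{unif} follows from \eqref{E1}.

Finally, let $f=0$ and $\Omega=\mathbb T^3$. The mean $\bar u$ of $u$ is conserved, and \eqref{bal} becomes
\[
\frac d{dt}\|u-\bar u\|_{L^2}^2+4D_0=0.
\]
By Poincar\'e's inequality and \eqref{korn}, $\|u-\bar u\|_{L^2}^2\le CD_0$. Hence, for all small $\eta>0$,
\[
\frac d{dt}\bigl(e^{\eta t}\|u-\bar u\|_{L^2}^2\bigr)+2e^{\eta t}D_0\le0,
\qquad\text{so that}\qquad\int_0^\infty e^{\eta t}D_0\,dt<\infty.
\]
Poincar\'e's inequality also gives $\mathcal H\le CD_1$, and $\mathcal H$ is bounded by \eqref{unif}. After decreasing $\eta$ if necessary, we deduce from \eqref{gron} that
\[
\frac{d\mathcal H}{dt}+\eta\mathcal H\le KD_0,
\]
with $K$ independent of time. Thus $e^{\eta t}\mathcal H(t)$ is bounded, and $H(t)$ decays exponentially. This completes the proof of Theorem \ref{main}.\qed

\begin{thebibliography}{99}
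\bibitem{Am} H. Amann, Heat-conducting incompressible viscous fluids, in \emph{Navier--Stokes Equations and Related Nonlinear Problems}, Plenum, New York, 1995, 231--243.

\bibitem{BFM} M. Bul\'\i\v cek, E. Feireisl and J. M\'alek, A Navier--Stokes--Fourier system for incompressible fluids with temperature dependent material coefficients, \emph{Nonlinear Anal. Real World Appl.} 10 (2009), 992--1015.

\bibitem{BKM} M. Bul\'\i\v cek, P. Kaplick\'y and J. M\'alek, An $L^2$-maximal regularity result for the evolutionary Stokes--Fourier system, \emph{Appl. Anal.} 90 (2011), 31--45.

\bibitem{BLM} M. Bul\'\i\v cek, R. Lewandowski and J. M\'alek, On evolutionary Navier--Stokes--Fourier type systems in three spatial dimensions, \emph{Comment. Math. Univ. Carolin.} 52 (2011), 89--114.

\bibitem{CC} S. Chapman and T. G. Cowling, \emph{The Mathematical Theory of Non-uniform Gases}, 3rd ed., Cambridge University Press, 1970.

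\bibitem{CFS} O. Cuvillier, F. Fanelli and E. Salguero, Well-posedness of the Kolmogorov two-equation model of turbulence in optimal Sobolev spaces, \emph{J. Evol. Equ.} 23 (2023).

\bibitem{FM} E. Feireisl and J. M\'alek, On the Navier--Stokes equations with temperature-dependent transport coefficients, \emph{Differ. Equ. Nonlinear Mech.} (2006), Art. ID 90616.

\bibitem{GL} Z. Guo and Q. Li, Global existence and large time behaviors of the solutions to the full incompressible Navier--Stokes equations with temperature-dependent coefficients, \emph{J. Differential Equations} 274 (2021), 876--923.

\bibitem{Ho} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, \emph{J. Differential Equations} 120 (1995), 215--254.

\bibitem{HLZ} X. Huang, J. Li and R. Zhang, Global large strong solution of the 3D inhomogeneous Navier--Stokes equations with density-dependent viscosity, arXiv preprint, August 2024.

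\bibitem{JM} A. J\"ungel and D. Matthes, The Derrida--Lebowitz--Speer--Spohn equation: existence, nonuniqueness, and decay rates of the solutions, \emph{SIAM J. Math. Anal.} 39 (2008), 1996--2015.

\bibitem{La} O. A. Ladyzhenskaya, New equations for the description of the motions of viscous incompressible fluids, and global solvability for their boundary value problems, \emph{Trudy Mat. Inst. Steklov.} 102 (1967), 85--104.

\bibitem{LL} J. Lederer and R. Lewandowski, A RANS 3D model with unbounded eddy viscosities, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24 (2007), 413--441.

\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models}, Oxford University Press, 1996.

\bibitem{MNRR} J. M\'alek, J. Ne\v cas, M. Rokyta and M. R\r{u}\v zi\v cka, \emph{Weak and Measure-valued Solutions to Evolutionary PDEs}, Chapman \& Hall, 1996.

\bibitem{Na} J. Naumann, On the existence of weak solutions to the equations of non-stationary motion of heat-conducting incompressible viscous fluids, \emph{Math. Methods Appl. Sci.} 29 (2006), 1883--1906.

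\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, 2nd ed., Springer, 2011.

\bibitem{WZ} C. Wang and Z. Zhang, Global well-posedness for the 2-D Boussinesq system with the temperature-dependent viscosity and thermal diffusivity, \emph{Adv. Math.} 228 (2011), 43--62.

\bibitem{Yu} H. Yu, Global existence of strong solutions to the 3D isentropic compressible Navier--Stokes equations with density-dependent viscosities, \emph{Math. Methods Appl. Sci.} 46 (2023).
\end{thebibliography}

\end{document}
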